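\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,hyperref,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand*{\E}{\mathbb{E}}
\renewcommand*{\P}{\mathbb{P}}
\DeclareMathOperator{\mean}{mean}

\title{On a question of Ben Arous, Fribergh and Sidoravicius concerning the speed of biased random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ben Arous, Fribergh and Sidoravicius asked whether the $\lambda$-biased random walk on a Galton--Watson tree without leaves becomes faster when the offspring distribution is increased stochastically. We prove that it does, for every bias. We also prove that the same is true for trees with leaves when $\lambda\ge1$, and that this range cannot be enlarged. In particular, for $\lambda\ge 1$ the speed on a percolation cluster of any Galton--Watson tree is monotone in the percolation parameter. The proof relies on a coordinate in which the conductance recursion is a contraction.
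\end{abstract}

\section{Introduction}
Let $\nu$ be an offspring distribution with mean $m\in(1,\infty)$, generating function $f$ and extinction probability $q$, and let $T$ be the associated Galton--Watson tree. We say that $T$ has \emph{no leaves} if $\nu(0)=0$. For $\lambda>0$, the \emph{$\lambda$-biased random walk} $(X_n)$ moves from a non-root vertex with $k$ children to its parent with probability $\lambda/(\lambda+k)$, and to each child with probability $1/(\lambda+k)$. From the root it moves to a uniformly chosen child. Write $|X_n|$ for the distance to the root. Lyons, Pemantle and Peres \cite{LPP96} showed that, given that $T$ is infinite, the \emph{speed}
\[
v(\nu,\lambda):=\lim_{n\to\infty}|X_n|/n
\]
exists and is almost surely constant. It is positive precisely when $\lambda_c<\lambda<m$, where $\lambda_c=f'(q)$ if there are leaves and $\lambda_c=0$ if there are none.

A vertex with more children pushes the walk away from the root more strongly. Ben Arous, Fribergh and Sidoravicius \cite{BFS} therefore asked, for trees without leaves, whether $v(\nu_1,\lambda)\ge v(\nu_0,\lambda)$ whenever $\nu_1$ stochastically dominates $\nu_0$; see also \cite[Section 1.2]{MSZ}. The difficulty is that the two walks explore different parts of their trees, and that an additional branch may well be a slow one.

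We give a positive answer, and we also treat trees with leaves.

\begin{theorem}\label{thm:main}
Let $\nu_0\neq\nu_1$ be offspring distributions with means $m_0,m_1\in(1,\infty)$, and suppose that $\nu_1$ stochastically dominates $\nu_0$. Then $v(\nu_1,\lambda)>v(\nu_0,\lambda)$ for all $1\le\lambda<m_1$. If $\nu_0(0)=0$, then this inequality holds for all $0<\lambda<m_1$.
\end{theorem}

For $\lambda\ge m_1$ both speeds vanish. In the presence of leaves the condition $\lambda\ge1$ is best possible:

\begin{proposition}\label{prop:tight}
For each $\lambda\in(0,1)$ there are finitely supported supercritical distributions $\nu_0$ and $\nu_1$ such that $\nu_1$ stochastically dominates $\nu_0$ and $v(\nu_1,\lambda)=0<v(\nu_0,\lambda)$.
\end{proposition}

To our knowledge the best earlier result is that of Mehrdad, Sen and Zhu \cite{MSZ}. Using a coupling from \cite{BFS}, they proved the inequality for trees without leaves when $\lambda$ lies below a threshold that depends on $\nu_0$ and $\nu_1$. Their threshold is smaller than $4/23$, or than $4d/23$ if every vertex has at least $d$ children. They also remark that the cases where $\lambda$ is close to $m_0$ or equal to $1$ follow from continuity and from the explicit formula in \cite{LPP95}, respectively. A comparison of a different kind is the bound $v(\nu,\lambda)\le(m-\lambda)/(m+\lambda)$ of Chen \cite{C} and Vir\'ag \cite{V}. We keep $\lambda$ fixed throughout. For work on the dependence of the speed on $\lambda$, see \cite{BFS,SWX,MK,S}.

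Our method comes from the work of Peters and Regts \cite{PR} on roots of the independence polynomial. They regard a recursion for ratios on trees as a dynamical system, and find a logarithmic coordinate in which all maps that occur are contractions. We do the same for the recursion satisfied by escape probabilities. Here the contraction is used to derive inequalities between moments, and these control the derivative of A\"id\'ekon's formula \cite{A} for the speed.

\subsubsection*{Motivation}
Biased walks on percolation clusters model transport through a disordered medium under an external field \cite{BD,BF}. Opening edges creates new routes to infinity but also new dead ends, so its effect on the speed is unclear. For simple random walk on a percolation cluster of a Galton--Watson tree, Chen and Zhang \cite{CZ} gave a condition on the offspring distribution under which the speed increases with the percolation parameter. No condition is needed, and a bias may be added.

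\begin{corollary}\label{cor:perc}
Keep each edge of $T$ independently with probability $p>1/m$, and condition the cluster of the root to be infinite. For $\lambda\ge1$, the speed on this cluster is nondecreasing in $p$, and strictly increasing where it is positive. If $T$ is the $d$-ary tree, this holds for every $\lambda>0$.
\end{corollary}

\subsection*{Preliminaries}
We write $w=1-q$ and $\gamma=f'(q)<1$. The \emph{backbone} of an infinite tree consists of the vertices with infinitely many descendants. Given that $T$ is infinite, its backbone is a Galton--Watson tree with generating function $(f(q+ws)-q)/w$. It has no leaves, its mean is $m$, and each of its vertices has exactly one child with probability $\gamma$.

Attach a parent to the root of $T$, and let $\beta$ be the probability, given $T$, that the walk started at the root never visits this parent. This is an effective conductance, so it vanishes if $T$ is finite and otherwise depends only on the backbone. For $\lambda<m$ it is almost surely positive when $T$ is infinite \cite{L}.

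\begin{theorem}[A\"id\'ekon \cite{A}]\label{thm:aidekon}
Let $\lambda_c<\lambda<m$. Let $N$ have law $\nu$ and let $\beta_0,\beta_1,\dots$ be copies of $\beta$, all independent. Then
\[
v(\nu,\lambda)=\E\bigg[\frac{(N-\lambda)\beta_0}{\lambda-1+\sum_{i=0}^N\beta_i}\bigg]\bigg/\,\E\bigg[\frac{(N+\lambda)\beta_0}{\lambda-1+\sum_{i=0}^N\beta_i}\bigg],
\]
where both expectations are finite and the integrands are $0$ when $\beta_0=0$.
\end{theorem}

In \cite{A} this is stated for $f'(q)<\lambda<m$. For trees without leaves it is used on all of $(0,m)$ in \cite{SWX}, and we include a proof of that extension in the appendix.

For a finite nonzero measure $\pi$ on $[0,1]$ we put $\mean(\pi)=\int z\,d\pi/\int d\pi$.

\medskip
\noindent{\bf Organization}
Section~\ref{sec:setup} rewrites the speed in terms of a recursively defined ratio and deals with $\lambda\le1$. Section~\ref{sec:coordinate} introduces the contracting coordinate and derives the inequalities needed for $\lambda>1$. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Section~\ref{sec:conclusion} lists two questions.

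\section{Setup}\label{sec:setup}
Let $\nu_0,\nu_1$ be as in Theorem~\ref{thm:main} and put $\nu_t=(1-t)\nu_0+t\nu_1$. The mean $m_t$ of $\nu_t$ is strictly increasing in $t\in[0,1]$. We construct the corresponding trees $T_t$ together. Give each potential vertex an independent triple $(N_0,N_1,U)$, where $N_0\le N_1$ have laws $\nu_0,\nu_1$ and $U$ is an independent uniform variable on $(0,1)$. In $T_t$ this vertex has $N_t$ children, where $N_t=N_1$ if $U\le t$ and $N_t=N_0$ otherwise. Thus $T_t$ grows with $t$.

\subsection{Simple random walk}
For $\lambda=1$, symmetry reduces Theorem~\ref{thm:aidekon} to the formula of \cite{LPP95}:
\begin{equation}\label{eq:srw}
(1-q^2)\,v(\nu,1)=\E\Big[\frac{N-1}{N+1}(1-q^{N+1})\Big]=2\int_q^1(s-f(s))\,ds.
\end{equation}

\begin{proposition}\label{prop:srw}
The function $t\mapsto v(\nu_t,1)$ is strictly increasing.
\end{proposition}
\begin{proof}
Let a dot denote the derivative in $t$. We have $\dot f=-h$, where
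\[
h(s)=(1-s)\sum_{k\ge0}\P(N_0\le k<N_1)s^k,
\]
and so $\dot q=-h(q)/(1-\gamma)$. Since $h(s)/(1-s)$ is nondecreasing, $(1-q)h(q)\le2\int_q^1h$. Since $s-f(s)\le(1-\gamma)(s-q)$, equation \eqref{eq:srw} gives $v\le(1-\gamma)(1-q)/(1+q)$. Differentiating \eqref{eq:srw} we find
\[
(1-q^2)\dot v=2\int_q^1h+2q\dot qv\ge\Big(1-\frac{2q}{1+q}\Big)\,2\int_q^1h>0.\qedhere
\]
\end{proof}

\subsection{A recursion for ratios}
Let $\lambda\ne1$ and $\lambda<m$. If $\beta_1,\dots,\beta_N$ are the values of $\beta$ for the subtrees of the children of the root, the Markov property gives
\begin{equation}\label{eq:beta}
\beta=\frac{C}{\lambda+C},\qquad C:=\sum_{i=1}^N\beta_i.
\end{equation}
Moreover, $\beta$ is the decreasing limit of the values obtained by starting this recursion from $1$ at depth $k$, as $k\to\infty$. In particular $\beta$ increases with the tree. Define
\[
R=\frac{C}{\lambda-1+C},\qquad O(z)=\frac{z}{1-z}.
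\]
Then $O(R)=C/(\lambda-1)$ and $O(R/\lambda)=\beta/(\lambda-1)$, so \eqref{eq:beta} becomes
\begin{equation}\label{eq:rec}
O(R)=\sum_{i=1}^NO(R_i/\lambda).
\end{equation}
Almost surely, $R=0$ if and only if $T$ is finite. Since $\E C=m\,\E\beta>0$,
\begin{equation}\label{eq:distinct}
\text{the law of $R$ determines $m$.}
\end{equation}

\begin{lemma}\label{lem:speed}
Let $\lambda_c<\lambda<m$, $\lambda\neq1$, and let $R'$ be an independent copy of $R$. Then
\[
\frac1{v(\nu,\lambda)}=1+\frac{2\lambda}{\lambda-1}\Big(\frac\rho\sigma-1\Big),\qquad\text{where}\quad\sigma=\E\frac{RR'}{\lambda-RR'},\quad\rho=\E\frac{R}{\lambda-RR'}.
\]
\end{lemma}
\begin{proof}
Write $\beta_0=(\lambda-1)O(R'/\lambda)$ and $C=(\lambda-1)O(R)$. By exchangeability of the $\beta_i$,
\begin{align*}
\E\frac{N\beta_0}{\lambda-1+\beta_0+C}&=\E\frac{C}{\lambda-1+\beta_0+C}=\E\frac{R(\lambda-R')}{\lambda-RR'}=\lambda\rho-\sigma,\\
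\E\frac{\lambda\beta_0}{\lambda-1+\beta_0+C}&=\E\frac{\lambda R'(1-R)}{\lambda-RR'}=\lambda(\rho-\sigma).
\end{align*}
By Theorem~\ref{thm:aidekon}, $1/v$ is the sum of these two quantities divided by their difference.
\end{proof}

This formula already suffices when $\lambda<1$.

\begin{proposition}\label{prop:small}
Let $\lambda<1$, and let $\nu,\nu'$ be offspring distributions with different means in $(1,\infty)$. Suppose that $\nu'$ has at least the survival probability of $\nu$, and that its backbone offspring distribution stochastically dominates that of $\nu$. If $v(\nu,\lambda)>0$, then $v(\nu',\lambda)>v(\nu,\lambda)$.
\end{proposition}
\begin{proof}
The assumptions give $\lambda_c(\nu')\le\lambda_c(\nu)$, so Lemma~\ref{lem:speed} applies to both distributions. An infinite path has $C=1-\lambda$, and the backbone almost surely branches. Hence $C>1-\lambda$ and $R>1$ when $T$ is infinite. Let $B,B'$ be independent copies of $1/R$ for the backbone. Separating in $\rho$ the event $R'=0$, we get
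\begin{equation}\label{eq:small}
\frac1v=1+\bigg(\lambda\,\E\frac{2-B-B'}{1-\lambda BB'}+\frac{2q}{w}\,\E\frac1B\bigg)\bigg/\,\E\frac{1-\lambda}{1-\lambda BB'}.
\end{equation}
The derivative of the first integrand in $B$ has the sign of $-1+2\lambda B'-\lambda B'^2<0$, and likewise for $B'$. The integrand in the denominator is strictly increasing in both variables. On passing from $\nu$ to $\nu'$, the quotient $q/w$ does not increase, while $B$ increases stochastically and, by \eqref{eq:distinct}, changes its law. So \eqref{eq:small} strictly decreases.
\end{proof}

When there are leaves, a larger tree can have a thinner backbone. This is the source of our counterexample.

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
Choose $a\in(\lambda,1)$. Let $\nu_1(1)=a$ and $\nu_1(0)=\nu_1(k)=(1-a)/2$, and obtain $\nu_0$ by moving the mass at $1$ to $0$. Then $\lambda_c(\nu_1)\ge a>\lambda$. As $k\to\infty$, the extinction probability $q$ of $\nu_0$ tends to $(1+a)/2$, so $\lambda_c(\nu_0)=k(1-a)q^{k-1}/2$ tends to $0$. Any large $k$ will do.
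\end{proof}

From now on $\lambda>1$, and we write $x=1/\lambda$. Then $0\le R<1$, and in terms of the moments $r_n=\E R^n$, with $r_0=1$,
\[
\sigma=\sum_{n\ge1}x^nr_n^2,\qquad\rho=\sum_{n\ge1}x^nr_nr_{n-1}.
\]
By Lemma~\ref{lem:speed}, the speed is a strictly increasing function of $\sigma/\rho$. The partial derivative of $\sigma/\rho$ with respect to $r_n$ is $c_n/\rho^2$, where
\begin{equation}\label{eq:cn}
c_n=x^n\big(2\rho r_n-\sigma(r_{n-1}+xr_{n+1})\big),\qquad n\ge1.
\end{equation}
All moments increase with the tree, so it would be enough to know that all $c_n$ are positive. This is false for general distributions on $[0,1)$, but we will deduce it from \eqref{eq:rec} when there are no leaves. With leaves the coefficient $c_1$ contains a negative term, and we must show that the higher moments grow fast enough to compensate for it.

\section{A change of coordinates}\label{sec:coordinate}
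Throughout this section $\nu$ is fixed and $1<\lambda<m$.

\subsection{Trees without leaves}\label{sec:noleaves}
Assume that $\nu(0)=0$. For real $\ell$ put $[\ell]=(\lambda^\ell-1)/(\lambda-1)$, and consider the coordinate
\[
L=-\log R/\log\lambda\in(0,\infty).
\]
Then $\beta=1/[L+1]$, which is the gambler's ruin formula for a path of length $L+1$. So $L$ is an effective length of the tree. The recursion reads $1/[L]=\sum_i1/[L_i+1]$. As a function of the first child it is the map $F_b$ defined by
\[
\frac1{[F_b(\ell)]}=\frac1{[\ell+1]}+b,
\]
where $b\ge0$ is the contribution of the other children. We have $0<F_b(\ell)\le\ell+1$, with equality only for $b=0$. Since $\psi(\ell)=\lambda^\ell/[\ell]^2$ is strictly decreasing on $(0,\infty)$,
\begin{equation}\label{eq:contraction}
0<F_b'(\ell)=\frac{\psi(\ell+1)}{\psi(F_b(\ell))}\le1,\qquad\text{with equality only for }b=0.
\end{equation}

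Follow the ray from the root that always takes the first child. Let $L^{(k)}$ and $b_k$ be the values of $L$ and $b$ at depth $k$ on this ray. The $b_k$ are i.i.d., and $L^{(k)}$ is a copy of $L$ that is independent of $b_0,\dots,b_{k-1}$. Put
\[
\ell_{-1}=-1,\qquad\ell_0=0,\qquad\ell_k=F_{b_0}\circ\dots\circ F_{b_{k-1}}(0).
\]

\begin{lemma}\label{lem:approx}
For $k\ge0$ we have $0\le\ell_k-\ell_{k-1}\le1$ and $\ell_k\le L\le\ell_k+L^{(k)}$. Almost surely $\ell_k\to L$.
\end{lemma}
\begin{proof}
The inequalities follow from \eqref{eq:contraction}, from $0<F_b(0)\le1$, and from $L=F_{b_0}\circ\dots\circ F_{b_{k-1}}(L^{(k)})$. Let $D=L-\lim\ell_k$, and let $D'$ be the same quantity for the subtree of the first child. By \eqref{eq:contraction} we have $D\le D'$, with strict inequality if $b_0>0$ and $D'>0$. As $D$ and $D'$ have the same law, they are almost surely equal. Since $b_0$ is independent of $D'$ and $\P(b_0>0)>0$, it follows that $D'=0$.
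\end{proof}

We express the consequences in terms of
\begin{equation}\label{eq:notation}
A=R/\lambda=x^{L+1},\qquad\mu_n=\E A^n,\qquad\mu=\mu_1,\qquad u=O(\mu),\qquad y_n=\mu+(1-\mu)[n].
\end{equation}
Note that $y_1=1$ and $y_{n+1}-y_n=(1-\mu)\lambda^n$.

\begin{lemma}\label{lem:moments}
The following hold.
\begin{itemize}
\item[(i)] The sequence $(\mu_ny_n)_{n\ge1}$ is nonincreasing. In particular $\mu_n\le\mu/y_n$.
\item[(ii)] $\E(1-A)^2\ge(1+u/3)\,\E(1-A)^3$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $z_k=x^{\ell_k+1}$. By Lemma~\ref{lem:approx}, $z_k$ decreases from $z_{-1}=1$ to $A$, and $z_{k-1}\le\lambda z_k$. Also $A\ge\lambda z_kA^{(k)}$, where $A^{(k)}=x^{L^{(k)}+1}$ is a copy of $A$ independent of $(z_{k-1},z_k)$. Let $W$ be continuous and nonincreasing on $(0,1]$, with $W(1)=0$. Writing $W(A)$ as a telescoping sum, we obtain
\begin{equation}\label{eq:nbu}
\E[A^nW(A)]\ge\mu_n\,\E\sum_{k\ge0}(\lambda z_k)^n\big(W(z_k)-W(z_{k-1})\big).
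\end{equation}
This is a lattice version of the `new better than used' property of reliability theory \cite{BP}.

For (i), apply \eqref{eq:nbu} with exponent $n+1$ and $W(z)=1/z-1$. With $s=z_{k-1}/z_k\in[1,\lambda]$, the $k$th summand is
\[
\lambda^{n+1}z_k^n(1-1/s)=\lambda^{n+1}\frac{z_{k-1}^n-z_k^n}{s+\dots+s^n}\ge\frac{\lambda^n}{[n]}(z_{k-1}^n-z_k^n).
\]
Hence $\mu_n-\mu_{n+1}\ge\mu_{n+1}\lambda^n(1-\mu_n)/[n]$. If $\mu_n\le\mu/y_n$, then $1-\mu_n\ge(1-\mu)[n]/y_n$, and therefore $\mu_n/\mu_{n+1}\ge y_{n+1}/y_n$. So (i) follows by induction.

For (ii), take $n=1$ and $W(z)=(1-z)^2$. Since $\lambda z_k\ge z_{k-1}$, the sum in \eqref{eq:nbu} is at least
\[
\int_A^12z(1-z)\,dz=A(1-A)^2+\tfrac13(1-A)^3.
\]
Thus $\E[A(1-A)^2]\ge\frac u3\E(1-A)^3$. Now add $\E(1-A)^3$ to both sides.
\end{proof}

\begin{corollary}\label{cor:positive}
If $\nu(0)=0$, then $c_n>0$ for all $n\ge1$.
\end{corollary}
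\begin{proof}
By Lemma~\ref{lem:moments}(i),
\[
\rho=\mu+\sum_{n\ge2}\lambda^{n-1}\mu_n\mu_{n-1}\le\mu+\frac{\mu^2}{1-\mu}\sum_{n\ge2}\Big(\frac1{y_{n-1}}-\frac1{y_n}\Big)=\frac{\mu}{1-\mu}.
\]
Since $r_1r_{n-1}\le r_n\le r_{n-1}$ and $\mu=xr_1$, we also have
\[
0\le\sum_{n\ge1}x^n(r_{n-1}-r_n)(r_n-r_1r_{n-1})=(1+r_1)\rho-(1+\mu)\sigma-\mu.
\]
Together these give $(1+xr_2)\sigma\le(1+\mu)\sigma\le(r_1+\mu)\rho<2r_1\rho$, that is, $c_1>0$. The quotient $(r_{n-1}+xr_{n+1})/r_n$ is the mean of $1/R+xR$ under the law of $R$ weighted by $R^n$. As $1/z+xz$ is decreasing on $(0,1]$, this quotient is nonincreasing in $n$. Hence $c_n>0$ for every $n$.
\end{proof}

\subsection{Trees with leaves}\label{sec:leaves}
We now allow $\nu(0)>0$. The symbols $L$ and \eqref{eq:notation} will refer to the backbone, as will $\bar r_n,\bar\sigma,\bar\rho,\bar c_n$. We have $r_n=w\bar r_n$ for $n\ge1$, so that $\sigma=w^2\bar\sigma$ and $\rho=w^2\bar\rho+wq\mu$. Substitution in \eqref{eq:cn} yields
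\begin{equation}\label{eq:split}
c_n=w^3\bar c_n+w^2q\big(2\mu\mu_n-x\bar\sigma\mathbf 1_{n=1}\big),\qquad\text{where}\quad x\bar\sigma=\sum_{j\ge1}\lambda^{j-1}\mu_j^2.
\end{equation}

The first branching vertex of the backbone lies at depth $k$ with probability $(1-\gamma)\gamma^k$. Since $F_0(\ell)=\ell+1$, the variable $L$ is the sum of this depth and an independent positive variable. Weighting the law by $A/\mu$ preserves this independence, and turns the depth into a variable $K$ with
\[
\P(K=k)=(1-\gamma x)(\gamma x)^k,\qquad G_n:=\E x^{(n-1)K}=\frac{1-\gamma x}{1-\gamma x^n}.
\]
So there is a variable $H\ge0$, independent of $K$, such that
\begin{equation}\label{eq:tilt}
\mu_n/\mu=\E x^{(n-1)(K+H+1)}\le x^{n-1}G_n\qquad\text{for all }n\ge1.
\end{equation}
The same decomposition gives $\mu\le x(1-\gamma)/(1-\gamma x)$, and hence
\begin{equation}\label{eq:G2}
\frac1{xG_2}=1+\lambda\frac{1-x}{1-\gamma x}\le1+\lambda(1-\mu).
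\end{equation}

The second term of \eqref{eq:split} will enter through the following quantity, defined for a random variable $Z$ in $[0,1]$:
\[
\Phi(Z)=\sum_{n\ge1}2nG_n\frac{\mu_n}{\mu}\,\E Z^{n-1}-\sum_{n\ge1}\lambda^{n-1}\Big(\frac{\mu_n}{\mu}\Big)^2.
\]
It is affine in the law of $Z$. We need two cases in which it is nonnegative. The first will correspond to a new child that makes a finite tree infinite, and the second to a change in a tree that is already infinite.

\begin{lemma}\label{lem:pivotal}
If $Z_0$ has density $\P(A>z)/\mu$ on $[0,1]$, then $\E Z_0\ge\mu/2$ and $\Phi(Z_0)\ge0$.
\end{lemma}
\begin{proof}
We have $n\,\E Z_0^{n-1}=\mu_n/\mu$, and in particular $\E Z_0=\mu_2/(2\mu)\ge\mu/2$. Let $K,K',K''$ be independent copies of $K$, and let $h$ be an independent sum of two independent copies of $H$. Summing geometric series with the help of \eqref{eq:tilt},
\[
\Phi(Z_0)=\E\bigg[\frac2{1-x^{K+K'+K''+2+h}}-\frac1{1-x^{K'+K''+1+h}}\bigg].
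\]
Condition on $h$ and on $K+K'+K''=k$. All $\binom{k+2}2$ triples are equally likely, so $K'+K''=j$ has probability $(j+1)/\binom{k+2}2$ for $0\le j\le k$. Since $(1-x^s)/s$ decreases in $s$,
\[
\frac{1-x^{k+2+h}}{1-x^{j+1+h}}\le\frac{k+2+h}{j+1+h}\le\frac{k+2}{j+1}.
\]
The conditional mean of the right-hand side is exactly $2$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:nonpivotal}
If $\lambda\ge2$, or if $O(\E Z)\ge\frac u3+\frac u{u+6}$, then $\Phi(Z)\ge0$.
\end{lemma}
\begin{proof}
Put $\delta=1-\mu=1/(1+u)$ and $S=\sum_{n\ge1}\lambda^{n-1}/y_n^2$. By Lemma~\ref{lem:moments}(i) we have $\Phi(Z)\ge2-S$. We bound $S$ in two ways. From $\mu\le x$ we get $y_n\ge\lambda^{n-1}$, so $S\le\lambda/(\lambda-1)$. Next, with $e=\lambda\delta/2$ we have $y_n-y_{n-1}\ge2e$, and thus $y_n^2\ge(y_{n-1}+e)(y_n+e)$ for $n\geq 2$. It follows that
\begin{equation}\label{eq:S}
S\le1+\frac1\delta\sum_{n\ge2}\Big(\frac1{y_{n-1}+e}-\frac1{y_n+e}\Big)=1+\frac2{2\delta+\lambda\delta^2}.
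\end{equation}
The first bound gives $S\le2$ if $\lambda\ge2$. The second gives $S\le2$ if $\lambda<2$ and $\lambda\delta^2\ge1$, since then $\delta>1/2$. So we may assume that $\lambda\delta^2<1$ and that
\[
\E Z\ge a:=O^{-1}\Big(\frac u3+\frac u{u+6}\Big)=\frac{u(u+9)}{u^2+12u+18}.
\]
By \eqref{eq:tilt} and Jensen's inequality,
\[
\Phi(Z)\ge\sum_{n\ge1}\Big(\frac{\mu_ny_n}{\mu}\Big)^2\,\frac{\lambda^{n-1}}{y_n^2}\,(2na^{n-1}-1).
\]
The sequence $2na^{n-1}$ is log-concave, starts at $2$ and tends to $0$. So the last factor changes sign once, from positive to negative. The first factor is positive and nonincreasing by Lemma~\ref{lem:moments}(i). Replacing it by its value at the change of sign can only decrease the sum. Hence it suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{n\ge1}\frac{2n(\lambda a)^{n-1}}{y_n^2}\ge S.
\end{equation}

From $y_n\ge\lambda^{n-1}$ we get $y_{n+1}/y_n\le1+\lambda\delta$. From $\lambda\delta^2<1$ we get $(1+\lambda\delta)^2\le\lambda(1+\delta)^2$. So the left-hand side of \eqref{eq:goal} is at least $2\big(1-a/(1+\delta)^2\big)^{-2}=2P^2/Q^2$, where
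\[
P=u^4+16u^3+70u^2+120u+72,\qquad Q=5u^3+51u^2+111u+72.
\]
On the other hand, \eqref{eq:S} gives $S\le1+\frac1\delta-\frac1{2+\delta}\le u+\frac53$. Finally,
\[
6P^2-(3u+5)Q^2=6u^8+117u^7+721u^6+1197u^5-1377u^4-4581u^3+603u^2+8208u+5184.
\]
This is positive for $u>0$, because the AM--GM inequality gives
\[
1197u^5+8208u\ge6000u^3,\qquad721u^6+603u^2\ge1300u^4,\qquad6u^8+5184\ge350u^4.
\]
This proves \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
We will follow a small change of the offspring distribution through the recursion \eqref{eq:rec}. Suppose that one term of the sum equals $O(z)$ and that the others add up to $b$. Then the value of $R$ is
\[
g_b(z):=O^{-1}(O(z)+b)=1-\frac{1-z}{1+b(1-z)}.
\]
Each $g_b$ is increasing and convex on $[0,1]$, and $g_0$ is the identity. The next lemma says that a sibling with an infinite subtree moves a perturbation to larger values of $R$.

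\begin{lemma}\label{lem:sibling}
Let $A$ and $u$ be as in Section~\ref{sec:leaves}, let $b\ge0$ be a constant, and put $Y=O(A)+b$. For a finite nonzero measure $\omega$ on $[0,1)$, define $\omega^+$ by
\[
\int h\,d\omega^+=\E\int h(g_Y(z))\,g_Y'(z)\,d\omega(z)\qquad\text{for continuous }h.
\]
Then $\mean(\omega^+)\ge g_{u/3}(\mean(\omega))$.
\end{lemma}
\begin{proof}
For $s\ge0$ let $M_j(s)=\E(1+O(A)+s)^{-j}$. Lemma~\ref{lem:moments}(ii) says that $M_2(0)/M_3(0)\ge1+u/3$. By the Cauchy--Schwarz inequality, $(M_2/M_3)'=3M_2M_4/M_3^2-2\ge1$. Hence $M_2(s)/M_3(s)\ge1+u/3+s$.

We have $1-g_Y(z)=(1+O(z)+Y)^{-1}$ and $g_Y'(z)=(1+O(z))^2(1-g_Y(z))^2$. Taking $s=O(z)+b$, we find
\[
\frac{\E[g_Y(z)g_Y'(z)]}{\E g_Y'(z)}=1-\frac{M_3(s)}{M_2(s)}\ge g_{u/3}(z).
\]
Both $\E g_Y'(z)$ and $g_{u/3}(z)$ are nondecreasing in $z$. By Chebyshev's association inequality, $\mean(\omega^+)$ is therefore at least the $\omega$-average of $g_{u/3}$. Jensen's inequality completes the proof.
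\end{proof}

Let $R_t$ be the value of $R$ for the tree $T_t$ of Section~\ref{sec:setup}, and let $f_t$ and $q_t$ belong to $\nu_t$. Since $q_t$ is a simple root of $f_t(s)=s$, it is continuous in $t$.

\begin{lemma}\label{lem:continuity}
Let $1<\lambda<m_0$. Then all moments of $R_t$ are continuous in $t$.
\end{lemma}
\begin{proof}
The variable $R_t$ is nondecreasing in $t$. Any fixed number of levels of $T_s$ and $T_t$ agree once $s>t$ is close enough to $t$. As $R_t$ is the infimum of its finite-depth approximations, it is right-continuous.

For left-continuity we use a symmetry argument familiar from sublinear elliptic equations \cite{BO}. Let $t>0$ and $R^-=\lim_{s\uparrow t}R_s$. Then $R_0\le R^-\le R_t$, and the law of $R^-$ also solves \eqref{eq:rec} with offspring distribution $\nu_t$. For $\xi>0$ put
\[
\varphi(\xi)=1-\E e^{-\xi O(xR_t)},\qquad\varphi^-(\xi)=1-\E e^{-\xi O(xR^-)},
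\]
and let $J(y)=1-f_t(1-y)$. Frullani's integral gives, for $z,z'\in[0,1)$,
\[
-\log(1-zz')=\int_0^\infty\big(1-e^{-\xi O(z)}\big)\big(1-e^{-\xi O(z')}\big)e^{-\xi}\,\frac{d\xi}\xi.
\]
Take independent copies of $R_t$ and $R^-$, and apply this to $(z,z')=(xR_t,R^-)$ and to $(z,z')=(xR^-,R_t)$. The left-hand sides are equal and bounded. Taking expectations and using \eqref{eq:rec},
\[
\int_0^\infty\big(\varphi\,J(\varphi^-)-\varphi^-J(\varphi)\big)e^{-\xi}\,\frac{d\xi}\xi=0.
\]
Now $0<\varphi^-\le\varphi$, and $J(y)/y$ is strictly decreasing. So $\varphi^-=\varphi$, and $R^-$ has the law of $R_t$.
\end{proof}

\subsection{Completing the proof}
The remaining case of Theorem~\ref{thm:main} is contained in the following statement.

\begin{theorem}\label{thm:precise}
Let $1<\lambda<m_0$. Then $t\mapsto v(\nu_t,\lambda)$ is strictly increasing on $[0,1]$.
\end{theorem}
\begin{proof}
Let $I(t)$ be the value of $\sigma/\rho$ for $\nu_t$. It is continuous by Lemma~\ref{lem:continuity}. So it suffices to fix $t<1$ and to show that $I(s)>I(t)$ for all $s>t$ sufficiently close to $t$. Suppose instead that $I(s)\le I(t)$ along a sequence $s\downarrow t$. Quantities written without $s$ or $t$ refer to $\nu_t$.

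\emph{Step 1: linearization.}
Let $\varepsilon_s=\E R_s-\E R_t$. This is positive by \eqref{eq:distinct}, and it tends to $0$. Let $\pi_s$ be the probability measure on $[0,1]$ with density $\P(R_t\le z<R_s)/\varepsilon_s$. Then
\[
\E R_s^n-\E R_t^n=\varepsilon_s\int nz^{n-1}\,d\pi_s\le n\varepsilon_s.
\]
After passing to a subsequence, $\pi_s$ converges weakly to a probability measure $\pi$. Thanks to the factors $x^n$ in $\sigma$ and $\rho$, we may differentiate term by term, and obtain
\begin{equation}\label{eq:derivative}
\sum_{n\ge1}nc_n\int z^{n-1}\,d\pi=\rho^2\lim\frac{I(s)-I(t)}{\varepsilon_s}\le0.
\end{equation}

\emph{Step 2: an equation for $\pi$.}
Let $R_{t,i}\le R_{s,i}$ be the values of $R$ for the two coupled trees grown from the $i$th potential child of the root. We pass from $O(R_t)=\sum_{i\le N_t}O(xR_{t,i})$ to $O(R_s)=\sum_{i\le N_s}O(xR_{s,i})$ by changing one term at a time. First we insert the terms $O(xR_{t,i})$ with $N_t<i\le N_s$. Then we replace $R_{t,i}$ by $R_{s,i}$ for $i=1,\dots,N_s$.

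Condition on $(N_t,N_s)$. In each move a term $O(\zeta)$ is raised to $O(\zeta')$, and the sum $Y$ of the other terms is independent of $(\zeta,\zeta')$. Let $\omega$ have density $\P(\zeta\le z<\zeta')$. The contribution of the move to $\varepsilon_s\int h\,d\pi_s$ is
\[
\E\int_{g_Y(\zeta)}^{g_Y(\zeta')}h(z)\,dz=\E\int h(g_Y(z))\,g_Y'(z)\,d\omega(z).
\]
For an insertion, $\omega$ is a multiple of the law $\omega_0$ of the variable $Z_0$ in Lemma~\ref{lem:pivotal}. For a replacement, $\omega=\varepsilon_s\mathcal S\pi_s$, where $\int h\,d(\mathcal S\pi)=x\int h(xz)\,d\pi(z)$.

On the event $Y=0$ the map $g_Y$ is the identity. The expected number of replacements with $Y=0$ is $\E\sum_{i=1}^{N_s}q_s^{i-1}q_t^{N_s-i}$, which tends to $f'(q)=\gamma$. On the event $Y>0$, condition on which of the other terms are nonzero, and on the values of all but the first of these. That first term is distributed as $O(A)$ for the backbone of $\nu_t$ or of $\nu_s$, so Lemma~\ref{lem:sibling} applies. By Lemma~\ref{lem:continuity}, the value of $u$ for $\nu_s$ tends to that for $\nu_t$.

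We add up all contributions and divide by $\varepsilon_s$. They are nonnegative measures of total mass $1$. Along a further subsequence we therefore obtain
\begin{equation}\label{eq:pi}
\pi=\gamma\mathcal S\pi+\kappa\omega_0+\eta,
\end{equation}
where $\kappa\ge0$, and where $\eta$ is a nonnegative measure which is either zero or satisfies
\begin{equation}\label{eq:eta}
O(\mean(\eta))\ge\frac u3+O\big(\min\{\mu/2,\ x\mean(\pi)\}\big).
\end{equation}
Since $\gamma\mathcal S$ multiplies mass by $\gamma x<1$, equation \eqref{eq:pi} gives $\pi=\sum_{k\ge0}(\gamma\mathcal S)^k(\kappa\omega_0+\eta)$. In other words, $\pi$ is the law of $x^KZ$, where $Z$ is independent of $K$ and has law proportional to $\kappa\omega_0+\eta$. So $\int z^{n-1}d\pi=G_n\E Z^{n-1}$. By \eqref{eq:split} and Corollary~\ref{cor:positive},
\[
\sum_{n\ge1}nc_n\int z^{n-1}\,d\pi\ge w^3\bar c_1+w^2q\mu^2\,\Phi(Z),\qquad\text{with }\bar c_1>0.
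\]
This contradicts \eqref{eq:derivative} once we know that $\Phi(Z)\ge0$.

\emph{Step 3: the sign of $\Phi(Z)$.}
By Lemma~\ref{lem:nonpivotal} we may assume that $\lambda<2$, and by Lemma~\ref{lem:pivotal} that $\eta\ne0$. Put $\theta=1/(3-2\mu)<1$. By \eqref{eq:G2} we have $x\mean(\pi)=xG_2\,\E Z\ge\theta\,\E Z$. Note that
\[
O(\mu/2)=\frac u{u+2},\qquad O(\theta\mu/2)=\frac u{u+6}.
\]
We claim that $\E Z\ge\mu/2$. If not, then $\mean(\eta)\le\E Z$, because $\mean(\omega_0)\ge\mu/2$. The function $O(z)-O(\theta z)$ is increasing, so \eqref{eq:eta} would give
\[
\frac u3\le O(\E Z)-O(\theta\,\E Z)\le\frac u{u+2}-\frac u{u+6}=\frac{4u}{(u+2)(u+6)}<\frac u3.
\]
This proves the claim. Inserting it in \eqref{eq:eta}, we get $O(\mean(\eta))\ge\frac u3+\frac u{u+6}$. The law of $Z$ is thus a mixture of a law covered by Lemma~\ref{lem:pivotal} and a law covered by Lemma~\ref{lem:nonpivotal}. Hence $\Phi(Z)\ge0$.
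\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $m_0\le\lambda<m_1$ we have $v(\nu_0,\lambda)=0<v(\nu_1,\lambda)$. The range $1<\lambda<m_0$ is covered by Theorem~\ref{thm:precise}, and $\lambda=1$ by Proposition~\ref{prop:srw}. If $\nu_0(0)=0$, then both trees equal their backbones, and Proposition~\ref{prop:small} covers $0<\lambda<1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:perc}]
The cluster of the root is a Galton--Watson tree with mean $pm$, whose offspring distribution increases stochastically with $p$. For $\lambda\ge1$ we apply Theorem~\ref{thm:main}. On the $d$-ary tree, the survival probability $w$ increases with $p$, and the backbone offspring distribution is $\mathrm{Bin}(d,pw)$ conditioned to be positive. These conditioned laws have monotone likelihood ratios, so they increase stochastically with $p$. For $\lambda<1$ we can therefore apply Proposition~\ref{prop:small}.
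\end{proof}

\section{Concluding remarks and questions}\label{sec:conclusion}
Theorem~\ref{thm:main} and Proposition~\ref{prop:tight} show that the speed is monotone for stochastic domination, on the class of all supercritical offspring distributions with finite mean, if and only if $\lambda\ge1$.

For trees without leaves, \eqref{eq:srw} expresses $v(\nu,1)$ as the mean of an increasing concave function of $N$. The bound of Chen and Vir\'ag also suggests that fluctuations in the number of children slow the walk down. Our proof does not address this, since it uses that one tree can be placed inside the other.

\begin{question}
For trees without leaves, is $v(\nu,\lambda)$ monotone in $\nu$ for the increasing concave order, for every $\lambda$?
\end{question}

For $\lambda<1$, our proof of Corollary~\ref{cor:perc} needs the backbone to grow stochastically with $p$.

\begin{question}
For which Galton--Watson trees is the speed on the percolation cluster nondecreasing in $p$ for every $\lambda>0$?
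\end{question}

\appendix
\section{The speed formula for trees without leaves}
Let $\nu(0)=0$. The theorem in \cite{A} gives the formula for the speed when $\nu(1)<\lambda<m$. For $\lambda<1$ that formula is equivalent to \eqref{eq:small} with the term containing $q$ omitted, and the remaining integrands are bounded. To extend it to all of $(0,1)$, it suffices to show that the speed and these expectations are real-analytic there.

In terms of $B=1/R$, the recursion \eqref{eq:rec} reads $1/(1-B)=\sum_i1/(1-\lambda B_i)$. Let $\lambda$ be complex with $|\lambda|<1$. If all $|B_i|\le1$, then each summand has real part greater than $1/2$, and so $|B|\le1$. The finite-depth approximations of $B$, which start from the value $1$, are therefore holomorphic and bounded by $1$ on the unit disk. They converge on $(0,1)$, and by Vitali's theorem on the whole disk. Hence the two expectations in \eqref{eq:small} are holomorphic for $|\lambda|<1$.

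For the speed, cut the trajectory at the times at which it crosses an edge for the first and last time. The pieces after the first cut are i.i.d., and the speed is their mean displacement divided by their mean duration \cite[Section 3]{LPP96}. By the branching property, the probability of a possible piece $\Gamma$ is the product of the transition probabilities along $\Gamma$, averaged over the tree. Fix $\lambda\in(0,1)$. As in \cite{BFS}, the increments of $|X_n|$ dominate those of a walk on $\mathbb Z$ that steps up with probability $1/(1+\lambda)>1/2$. Each regeneration time of that walk is a cut time, so the duration $|\Gamma|$ has an exponential moment. Given $\epsilon>0$, moving $\lambda$ within a small complex neighborhood multiplies the modulus of each of $\lambda/(\lambda+k)$ and $1/(\lambda+k)$ by at most $1+\epsilon$, uniformly in $k$. The weight of $\Gamma$ then grows by a factor of at most $(1+\epsilon)^{|\Gamma|}$. So both means are locally uniformly convergent sums of holomorphic functions, and the speed is real-analytic on $(0,1)$.

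\end{document}
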